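\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{subsection}

\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fF}{\mathfrak F}
\newcommand{\wt}{\widetilde}
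\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\td}{td}

\begin{document}

\title[Lifting \'etale sheaves on curves]{Lifting \'etale sheaves on curves to characteristic zero with constant characteristic cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14F20; Secondary 11S15, 14H30}
\keywords{Swan conductor, relative characteristic cycle, Oort conjecture, local Fourier transform}

\begin{abstract}
By a theorem of Deligne and Laumon, a family of \'etale sheaves on curves with constant conductor is locally acyclic. We prove that every constructible sheaf on a smooth projective curve in characteristic $p$ is the special fiber of such a family whose generic fiber has characteristic $0$. The lift has the same rank, its characteristic cycle specializes to the given one, and it is given by an exact and fully faithful functor. Locally, a representation of Swan conductor $s$ is the limit of $s$ pseudo-reflections colliding with one further tame singularity. This extends the lifting of characters given by the Oort conjecture to all ranks, and Grothendieck's lifting of tame sheaves to all sheaves.
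\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{}
An irregular singular point of a complex differential equation can often be obtained by letting regular singular points collide. Bessel's equation arises in this way from the hypergeometric equation; see \cite{Hiroe} for general results. Wild ramification is the \'etale counterpart of irregularity, so one may ask whether every wildly ramified sheaf on a curve is a limit of tame sheaves. Within characteristic $p$ the answer is negative already in rank $1$ (Example \ref{exequal}). We show that it is positive if the tame sheaves are taken in characteristic $0$.

\subsection{}\label{introsetting}
Let $k$ be an algebraically closed field of characteristic $p>0$, $\ell\neq p$ a prime and $\Lambda=\overline{\bF}_\ell$. Let $S$ be the spectrum of the integral closure of the Witt ring $\mathrm W(k)$ in an algebraic closure of its fraction field, with closed point $s$ and generic point $\eta$. Let $X\to S$ be a smooth projective curve with connected fibers. A constructible sheaf of $\Lambda$-modules $\cG$ of generic rank $n$ on a fiber $Y$ of $X$ has the characteristic cycle \cite{Saito17}
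\begin{equation}\label{cc}
CC(\cG)=-n[\bT^*_YY]-\sum_{y}\bigl(n-\dim\cG_y+\Sw_y\cG\bigr)[\bT^*_yY].
\end{equation}
Following Hu and Yang \cite[\S6]{HY}, a sheaf on $X$ has a \emph{relative characteristic cycle} if the characteristic cycles of its fibers are the fibers of one cycle on $\bT^*(X/S)$ whose components are open and equidimensional over $S$. The theorem of Deligne and Laumon \cite{Laumon81} relates this condition to local acyclicity. Both works start from a given family. We start from the special fiber and construct the family.

\begin{theorem}[proved in \ref{proofmain}]\label{main}
There exists an exact $\Lambda$-linear functor $\cG\mapsto\wt\cG$ from constructible sheaves on $X_s$ to constructible sheaves on $X$ with the following properties.
\begin{itemize}
\item[(i)] There is a functorial isomorphism $\wt\cG|_{X_s}\cong\cG$.
\item[(ii)] If $\cG$ is lisse on a dense open subset $U$ of $X_s$, then $\wt\cG$ is lisse outside a finite union of sections of $X\to S$ disjoint from $U$. In particular, the two fibers of $\wt\cG$ have the same generic rank.
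\item[(iii)] The morphism $X\to S$ is universally locally acyclic with respect to $\wt\cG$.
\item[(iv)] The relative characteristic cycle $CC(\wt\cG,X/S)$ exists.
\item[(v)] The functor $\cG\mapsto\wt\cG|_{X_\eta}$ is fully faithful, and $\mathrm R\Gamma(X_\eta,\wt\cG)\cong\mathrm R\Gamma(X_s,\cG)$.
\end{itemize}
\end{theorem}

Thus the constructible sheaves on $X_s$, with arbitrary ramification, form a full subcategory of the constructible sheaves on a curve in characteristic $0$. Lisse $\overline{\mathbb Q}_\ell$-sheaves lift as well (Corollary \ref{ladic}). Property (ii) is an essential part of the statement. Local acyclicity alone does not keep the rank constant, since a sheaf on $X$ may be wildly ramified along $X_s$.

The heart of the matter is the following local theorem. A \emph{pseudo-reflection} is a linear automorphism $g$ such that $g-1$ has rank $1$.

\begin{theorem}[Theorem \ref{sharp} and Corollary \ref{reflections}]\label{introlocal}
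Let $V$ be a continuous finite-dimensional representation over $\Lambda$ of the absolute Galois group of $k((t))$, and put $N=\Sw V$. There exist a finite extension $\cO$ of $\mathrm W(k)$, distinct non-zero elements $a_1,\dots,a_N$ of its maximal ideal, and a lisse sheaf on
\[
\Spec\cO[[t]]\Bigl[\frac1{t(t-a_1)\cdots(t-a_N)}\Bigr]
\]
whose restriction to $\Spec k((t))$ is $V$ and whose local monodromy at each $a_i$ is generated by a pseudo-reflection.
\end{theorem}

No smaller number of pseudo-reflections is possible (Lemma \ref{nearby}).

\subsection{}
For tame sheaves these results are due to Grothendieck \cite[XIII]{SGA1}. In rank $1$, Theorem \ref{introlocal} follows from the Oort conjecture on lifting cyclic covers. That conjecture was proved for order $p$ in \cite{SOS}, for order $p^2$ in \cite{GM}, and in general by Obus--Wewers \cite{OW} and Pop \cite{Pop}. We use it as an input.

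For other finite groups, lifting Galois covers is obstructed in general \cite{Bertin, CGH}. Garuti \cite{Garuti} lifted every Galois cover birationally, but his lifts have no control on the conductor and may have vanishing cycles. The obstructions do not apply to Theorem \ref{introlocal}, because we fix the rank and the conductor but let the monodromy group grow inside $\mathrm{GL}_n(\Lambda)$. It must be allowed to grow (Example \ref{exgroup}). Our results concern curves, and we make no claim in higher dimension.

\subsection{}
The proof starts from an idea of Henniart \cite{Henniart}: every irreducible local representation can be reduced to a character by tame induction, twisting by characters, and Laumon's local Fourier transform. Induction is compatible with lifting. So is the Fourier transform, since its Artin--Schreier kernel deforms to a Kummer kernel.

The difficulty is twisting. The tensor product of two lifts has too many branch points. For twists of representations of slope $<1$, we remove the excess by making two branch points cancel (Proposition \ref{fourierlift}). For larger slopes, we follow Pop's strategy of first deforming in characteristic $p$. The deformation is supplied by the next theorem.

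\begin{theorem}[Theorem \ref{density}]
Let $V$ be an irreducible representation of the Galois group of $k((t))$ whose rank is a power of $p$ and whose slope is greater than $1/p$ and not an integer. Then a finite sequence of deformations in characteristic $p$, with constant slope, leads from $V$ to a representation induced from a character.
\end{theorem}

\subsection{}
We fix notation in \S2 and recall patching and local Fourier transforms in \S3. In \S4 we show that representations with the largest possible number of moduli are induced from characters, and in \S5 we deform a given representation to one of them. The local theorem is proved in \S6 and the global one in \S7. Two examples in \S8 show the limits of the statements.

\section{Notation and conventions}

\subsection{}
Throughout, $k$ is an algebraically closed field of characteristic $p$, which is allowed to vary. Sheaves and representations have coefficients in $\Lambda=\overline\bF_\ell$ and are defined over a finite subfield.

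We put $K=k((t))$. We write $G_K$ for its Galois group, $G_K^r$ for the upper ramification groups and $P$ for the wild inertia group. A \emph{representation} is a continuous finite-dimensional representation of $G_K$. Its slopes are $<r$ if and only if $G_K^r$ acts trivially. It is \emph{pure} if it has a single slope. An irreducible $V$ is pure of slope $\Sw V/\rk V$.

If $k_0\subset k$ is algebraically closed, the map $G_K\to G_{k_0((t))}$ is surjective and preserves the ramification filtration. We say that $V$ is \emph{defined over $k_0$} if it factors through this map.

\subsection{}\label{induction}
For a finite separable extension $L=k((\tau))$ of $K$ and a representation $W$ of $G_L$, we have \cite[VI, \S2]{Serre}
\begin{equation}\label{swind}
\Sw(\Ind_{L/K}W)=\Sw W+w_{L/K}\rk W,\qquad w_{L/K}=\mathrm{ord}_\tau\frac{dt}{d\tau}-[L:K]+1.
\end{equation}
A representation is \emph{monomial} if it is induced from a character. An irreducible representation is \emph{primitive} if it is not induced from a proper subgroup. We call $V$ \emph{$P$-irreducible} if $V|_P$ is irreducible. For $p\nmid e$ we put $K_e=k((t^{1/e}))$.

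In each $G_K$-orbit of irreducible representations of $P$, choose a member. Its rank is a power of $p$, and its stabilizer is $G_{K_e}$ for some $e$. It extends to a representation $\sigma$ of the stabilizer, because the tame quotient is procyclic. Clifford theory gives a functorial decomposition
\begin{equation}\label{clifford}
V=\bigoplus_\sigma\Ind_{K_e/K}(\sigma\otimes T_\sigma),\qquad T_\sigma=\Hom_P(\sigma,V),
\end{equation}
in which $T_\sigma$ is tame and is exact in $V$. In particular, an irreducible representation of rank $ep^a$, with $p\nmid e$, is induced from a $P$-irreducible representation of $G_{K_e}$.

\subsection{}\label{characters}
Fix an embedding $\mathbb Q_p/\bZ_p\to\Lambda^\times$, and let $\psi$ be its restriction to $\bF_p$. For $m=jp^i$ with $p\nmid j$ and for $a\in k$, let $\chi_m(a)$ be the Artin--Schreier--Witt character attached to the Teichm\"uller vector $[at^{-j}]$ of length $i+1$. Every character of $G_K$ is uniquely a finite product
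\begin{equation}\label{normalform}
\omega\cdot\prod_{m\geq1}\chi_m(a_m)\qquad(\omega\text{ tame},\ a_m\in k),
\end{equation}
and its Swan conductor is the largest $m$ with $a_m\ne0$ \cite{KW}.

\begin{lemma}[cf. \cite{Henniart}]\label{twist}
If $V$ is $P$-irreducible of integral slope $r\geq1$, then $V=\chi_r(a)\otimes W$ with $a\neq0$ and $W$ of slope $<r$. Hence every $P$-irreducible $V$ of rank $>1$ can be written $\theta\otimes V'$, where $\theta$ is a character, $V'$ has non-integral slope, and neither slope exceeds that of $V$.
\end{lemma}

\begin{proof}
The group $G_K^r/G_K^{r+}$ is killed by $p$ and is central in $P/G_K^{r+}$. It therefore acts on $V$ by a character of order $p$. The refined Swan conductor embeds the group of such characters in $k\cdot t^{-r}dt/t$. For $r=jp^i$, it sends the restriction of $\chi_r(a)$ to $\pm ja^{p^i}t^{-r}dt/t$ \cite[\S1]{Saito09}, \cite[\S9]{AS}. So each such character is the restriction of some $\chi_r(a)$. The second assertion follows by iteration.
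\end{proof}

\subsection{}\label{DL}
We write ULA for universally locally acyclic. We use the following two results of Deligne and Laumon \cite[2.1.1, 5.1.1]{Laumon81}. Let $Y\to T$ be a smooth separated relative curve over an excellent Noetherian $\bZ[1/\ell]$-scheme. Let $D\subset Y$ be closed, finite and flat over $T$, let $j:Y-D\to Y$ be the inclusion, and let $\cL$ be lisse of constant rank on $Y-D$. For a geometric point $\bar t$ of $T$, put $\varphi(\bar t)=\sum_{y\in D_{\bar t}}(\rk\cL+\Sw_y\cL_{\bar t})$.
\begin{itemize}
\item[(a)] If $\varphi$ is constant, then $j_!\cL$ is ULA over $T$.
\item[(b)] Suppose that $T$ is a strictly henselian trait and that the special fiber of $D$ is one point $z$. Then the nearby cycles of $j_!\cL$ at $z$ lie in degree $1$, and their dimension is the generic value of $\varphi$ minus its special value.
\end{itemize}

\section{Patching and local Fourier transforms}

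The next lemma is a standard form of formal patching (cf. \cite{HS}).

\begin{lemma}\label{patching}
Let $R$ be a complete discrete valuation ring with algebraically closed residue field, $Y$ a smooth projective curve over $R$ with special fiber $Y_0$, and $D$ a finite union of sections. Restriction is an equivalence from lisse sheaves on $Y-D$ to systems consisting of
\begin{itemize}
\item a lisse sheaf on $Y_0-D$,
\item a lisse sheaf on $\Spec\widehat\cO_{Y,z}-D$ for each $z\in D\cap Y_0$, and
\item isomorphisms between their restrictions to the fraction fields of the rings $\widehat\cO_{Y_0,z}$.
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to treat finite \'etale covers. The normalization $B_z$ of $\widehat\cO_{Y,z}$ in the given local cover is finite and free, since $\widehat\cO_{Y,z}$ is regular of dimension $2$. Modulo each power of a uniformizer of $R$, the cover of $Y_0-D$ lifts uniquely. The lift agrees with $B_z$ on the punctured formal neighborhood of $z$, so the two glue to a finite locally free algebra. Grothendieck's existence theorem gives a finite flat cover of $Y$. Its branch locus is closed, misses $Y_0-D$, and lies in $D$ near each $z$. By properness it lies in $D$. Morphisms glue in the same way. Applied to the restrictions of a cover of $Y-D$, the construction returns the normalization of $Y$ in that cover.
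\end{proof}

\subsection{}\label{globalize}
Let $R$ be as above, with residue field $k$. A tame representation factors through some $\mathrm{Gal}(K_e/K)$. The cover $R[[t^{1/e}]]$ extends it functorially to a lisse sheaf on $\Spec R[[t]][1/t]$, which we call its \emph{tame lift}.

By the theorem of Katz and Gabber \cite{Katz}, every representation is the local monodromy at $0$ of a lisse sheaf on $\bG_{m,k}$ which is tame at $\infty$. Let $D\subset\bA^1_R$ be a non-empty finite union of sections through the origin of the special fiber. By Lemma \ref{patching}, every lisse sheaf on $\Spec R[[t]]-D$ extends to a lisse sheaf on $\bA^1_R-D$ which is a tame lift at $\infty$. We call such an extension a \emph{globalization}.

\subsection{}\label{laumon}
Let $\fF$ be the local Fourier transform $\fF^{(0,\infty)}_\psi$, where we use the coordinates $t=y$ at $y=0$ and $t=1/x$ at $x=\infty$. We recall its properties from \cite[2.3--2.5]{Laumon87}. They are stated there for $\overline{\mathbb Q}_\ell$-coefficients and hold with the same proofs for $\Lambda$.
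\begin{itemize}
\item[(a)] The functor $\fF$ is an exact equivalence from all representations onto those with slopes $<1$. We have $\rk\fF V=\rk V+\Sw V$ and $\Sw\fF V=\Sw V$. Thus $V$ is pure of slope $\rho$ if and only if $\fF V$ is pure of slope $\rho/(1+\rho)$. Tame characters are fixed by $\fF$.
\item[(b)] Let $\cM$ be lisse on $\bA^1-\{b\}$ and tame at $\infty$, with local monodromy $V$ at $b$. The sheaf $x\mapsto H^1_c(\bA^1-\{b\},\cM\otimes\cL_\psi(xy))$ has local monodromy $\chi_1(b)\otimes\fF V$ at $\infty$.
\item[(c)] Let $\cM$ be lisse on $\bG_m$, with $H^2_c(\bG_m,\cM)=0$, and suppose that its local monodromy $U$ at $\infty$ has slopes $<1$. The sheaf $x\mapsto H^1_c(\bG_m,\cM\otimes\cL_\psi(-xy))$ is lisse on $\bG_m$. The cokernel of the specialization map from its stalk at $0$ to its local monodromy at $0$ is $\fF^{-1}U$.
\end{itemize}
By (b), the functor $\fF$ commutes with extensions and automorphisms of $k$.

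\begin{lemma}\label{kappa}
Let $\kappa(V)$ be the tame factor $\omega$ of $\det V$ in \eqref{normalform}. If $V^P=0$, then $\kappa(\fF V)=\kappa(V)$.
\end{lemma}

\begin{proof}
Let $\cM$ be a Katz--Gabber extension of $V$, and $\cH$ the sheaf in \ref{laumon}(b) for $b=0$. A rank $1$ sheaf on $\bG_m$ of order prime to $p$ is a Kummer sheaf, so it is determined by its monodromy at either $0$ or $\infty$. Let $\cL_\omega(y)$ be the prime-to-$p$ part of $\det\cM$. By \ref{laumon}(a) and (c), the prime-to-$p$ part of $\det\cH$ is $\cL_\omega(1/x)$ at $0$, and hence everywhere. Now apply \ref{laumon}(b).
\end{proof}

\subsection{}\label{generization}
Let $k'$ be an algebraic closure of $k((c))$. A representation $V'$ of $G_{k'((t))}$ is a \emph{generization} of $V$ if some lisse sheaf on $\Spec k[[c,t]][1/t]$ restricts to $V$ on $k((t))$ and to $V'$ on $k'((t))$. A \emph{chain} is a finite sequence of representations, each a generization of the preceding one. Chains are preserved by twisting with a character and by induction from a finite separable extension, both being defined over the initial field $k$. The representation $\chi_m(a+c)$ is a generization of $\chi_m(a)$.

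\begin{lemma}\label{fourierfamily}
Let $U'$ be a generization of $U$, and suppose that both are pure of the same slope $\rho$, with $0<\rho<1$. Then $\fF^{-1}U'$ is a generization of $\fF^{-1}U$.
\end{lemma}

\begin{proof}
Put $R=k[[c]]$. By \ref{globalize}, the given family is the restriction at $y=\infty$ of a lisse sheaf $\cM$ on $\bG_{m,R}$ which is tame along $y=0$. Let $\pi:\bA^1_R\times\bG_m\to\bA^1_R$ be the projection, and put $\cH=\mathrm R^1\pi_!(\cM\otimes\cL_\psi(-xy))$. The Swan conductor at $y=\infty$ equals $\rk U$ on the locus $x\neq0$, and equals $\Sw U$ on the locus $x=0$. By \ref{DL}(a), $\cH$ is lisse on each of these loci.

Let $H$ be the stalk of $\cH$ at the closed point of the strictly local scheme $T=\Spec R[[x]]$. The canonical map from the constant sheaf $H_T$ to $\cH|_T$ is an isomorphism along $x=0$, and its cokernel is lisse on $x\neq0$. By \ref{laumon}(c), the two fibers of this cokernel are $\fF^{-1}U$ and $\fF^{-1}U'$.
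\end{proof}

\section{Generic representations}

In this section and the next, $n$ is a power of $p$ and $s\geq1$ is an integer. A representation has \emph{type} $(n,s)$ if it has rank $n$ and Swan conductor $s$.

\subsection{}\label{reduction}
Suppose that $n\nmid s$, and put $g=\gcd(n,s)$ and $e=(n+s)/g$. Then $g<n$, and both $s/g$ and $e$ are prime to $p$. If $V$ is irreducible of type $(n,s)$, then $\fF V$ is irreducible of rank $ge$. By \ref{induction},
\begin{equation}\label{henniart}
V=\fF^{-1}\Ind_{K_e/K}R,
\end{equation}
where $R$ is $P$-irreducible of type $(g,s)$. Its slope is the integer $s/g$.

\subsection{}
Let $a=(a_1,\dots,a_s)\in k^s$ be algebraically independent over $\bF_p$, and let $\omega$ be a tame character. We define $V_{n,s}(a,\omega)$, pure of type $(n,s)$, by induction on $n$ and then on $s$:
\[
V_{n,s}(a,\omega)=\begin{cases}
\omega\prod_{m\leq s}\chi_m(a_m)&\text{if }n=1,\\
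\fF^{-1}\Ind_{K_e/K}V_{g,s}(a,\omega)&\text{if }n\nmid s,\\
\chi_{s/n}(a_s)\otimes V_{n,s-1}((a_1,\dots,a_{s-1}),\omega)&\text{if }n>1\text{ and }n\mid s.
\end{cases}
\]
In the second line, $g$ and $e$ are as in \ref{reduction}, and $K_e$ is identified with $K$ by its uniformizer $t^{1/e}$. We call these representations \emph{generic}.

Let $\td V$ be the least transcendence degree over $\bF_p$ of an algebraically closed subfield of $k$ over which $V$ is defined.

\begin{lemma}\label{td}
If $V$ is $P$-irreducible of type $(n,s)$, then $\td V\leq s$. If equality holds, then $V$ is generic.
\end{lemma}

\begin{proof}
We use the same induction. The case $n=1$ follows from \eqref{normalform}. If $n\nmid s$, then $\td V\leq\td R$ in \eqref{henniart}, and we apply the lemma to $R$.

If $n>1$ and $n\mid s$, write $V=\chi_{s/n}(a_s)\otimes W$ as in Lemma \ref{twist}. Then $1\leq\Sw W\leq s-1$, so $\td V\leq1+\td W\leq s$. Equality forces $\td W=\Sw W=s-1$. In that case $W$ is generic, and $a_s$ is transcendental over the field generated by its parameters.
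\end{proof}

\begin{proposition}\label{genericmonomial}
If $n\nmid s$ and $s\geq2$, every generic representation of type $(n,s)$ is monomial.
\end{proposition}

\begin{proof}
We may assume that $k$ contains algebraically independent elements $b,a_1,\dots,a_{s-1}$. Let $L=k((\tau))$ be the extension of degree $n$ given by
\[
t=\tau^n(1+b\tau).
\]
It has $w_{L/K}=1$. Put $\theta=\prod_{m<s}\chi_m(a_m)$, formed with the uniformizer $\tau$, and $V_1=\Ind_{L/K}\theta$. By \eqref{swind}, $V_1$ has type $(n,s)$. We first show that $V_1$ is generic for a suitable choice of $a_1$.

Step 1. We arrange that $V_1$ is irreducible. Suppose that $n=2$, so that $s$ is odd and $s\geq3$. If $V_1$ were reducible, its composition factors would be $\chi$ and $\chi\varepsilon$, where $\varepsilon$ is the character of $L/K$ and has Swan conductor $1$. Then $\Sw V_1$ would be even or at most $2$, a contradiction.

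Suppose that $n\geq3$. A conjugate $\tau'=\gamma\tau\neq\tau$ has the form $\tau(1+y)$, where
\[
b\tau+(1+b\tau)y^{n-1}+b\tau y^n=0,\qquad |y|\leq1.
\]
Thus $|y|=|\tau|^{1/(n-1)}$, and $f=1/\tau-1/\tau'$ has a pole. For $a\in k$, triviality of the Artin--Schreier class of $af$ over $L\cdot\gamma L$ therefore imposes a non-trivial polynomial condition on $a$. It holds for only finitely many $a$. Hence only finitely many values of $a_1$ make $\theta$ and its $\gamma$-conjugate agree on the wild inertia group of $L\cdot\gamma L$. Translate $a_1$ by an element of $\overline\bF_p$ to avoid these values for all $\gamma$. By Mackey's criterion, $V_1$ is then $P$-irreducible.

Step 2. Suppose that $V_1$ is defined over $k_0$. The group $G_L$ is the stabilizer of a line in $V_1$, on which it acts by $\theta$. So $L$ and $\theta$ descend to an extension $L_0$ of $k_0((t))$. Choose a uniformizer $\tau_0$ of $L_0$ with $t=\tau_0^n+b_0\tau_0^{n+1}+\cdots$. Then $\tau_0=\tau+O(\tau^2)$ and $\tau_0^n=\tau^n+O(\tau^{2n})$, so $b=b_0\in k_0$. Now $L_0$ and $k_0((\tau))$ both descend $L$, so they are equal. By uniqueness in \eqref{normalform}, all $a_m$ lie in $k_0$. Hence $\td V_1=s$. By Lemma \ref{td}, $V_1$ and all its tame twists are generic.

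Step 3. The formula for the determinant of an induced representation gives
\[
\kappa(\Ind_{K_e/K}R)=\kappa(R)\cdot(\det\Ind_{K_e/K}1)^{\rk R}.
\]
Together with Lemma \ref{kappa}, this shows that $\kappa(V_{n,s}(a,\omega))$ is $\omega$ times a character depending only on $(n,s)$.

Let $V=V_{n,s}(a,\omega)$ be given. The $n$-th power map is bijective on tame characters, so some tame twist $V_2$ of $V_1$ has $\kappa(V_2)=\kappa(V)$. Then $V_2=V_{n,s}(a',\omega)$ with the same $\omega$. An automorphism of $k$ over $\overline\bF_p$ taking $a'$ to $a$ transports $V_2$ to $V$. Since $V_2$ is monomial, so is $V$.
\end{proof}

\section{Deformation to monomial representations}

We put $r_p=2$ for odd $p$, and $r_2=3$. The following lemma lets us raise very small slopes by a bounded amount. The description of primitive representations used in its proof goes back to Koch \cite{Koch}.

\begin{lemma}\label{heisenberg}
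Let $W$ be primitive, of rank $>1$ and slope $\leq1/p$. Then $W$ has a $P$-irreducible generization of slope $<r_p$, all of whose twists by characters have slope $>1/p$.
\end{lemma}

\begin{proof}
Step 1. We describe the image of $G_K$. Write it as $Q\rtimes C$, where $Q$ is the image of $P$ and $C$ is cyclic of order $m$ prime to $p$. Since $W$ is primitive, $Q$ acts irreducibly, and every abelian subgroup of $Q$ normal in $Q\rtimes C$ acts by scalars. So the characteristic abelian subgroups of $Q$ are cyclic and central. By P.~Hall's theorem \cite[III, 13.10]{Huppert}, $Q$ is the central product of its center $Z$ and an extraspecial group. Thus $M=Q/Z$ is a symplectic $\bF_p$-vector space. It has no non-zero $C$-stable totally isotropic subspace. In particular, a generator of $C$ has neither $1$ nor $-1$ as an eigenvalue on $M$.

Put $E=[Q,C]$. By coprime action, $E$ maps onto $M$, and $E/[E,E]$ has no non-zero $C$-fixed element. Hence $E\cap Z=[E,E]\cong\bF_p$. We can write $E=M\times\bF_p$, with the law
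\[
(x,z)(x',z')=(x+x',z+z'+B(x,x'))
\]
for a $C$-invariant bilinear form $B$. Indeed, for odd $p$, the $p$-th power map is a $C$-invariant linear form on $M$ and so vanishes; we take half the commutator form. For $p=2$, we average over $C$ a bilinear form whose restriction to the diagonal is the squaring map. Since $H^1(C,\Hom(M,\bF_p))=0$, we may assume that $C$ acts on the first coordinate only.

Step 2. We write $W$ by equations. Let $K_m=k((u))$, with $u^m=t$, and identify its Galois group over $K$ with $C$. Let $A$ be $k$ or $k[[c]]$, and let $\phi$ be the Frobenius on the second factor of $M\otimes A((u))$. For $f\in M\otimes A((u))$ invariant under the diagonal action of $C$, the equations
\begin{equation}\label{lang}
\phi x-x=f,\qquad z^p-z=B(f,x)
\end{equation}
say that $\phi(x,z)=(f,0)(x,z)$. They define an $E$-torsor over $A((u))$ with a semilinear action of $C$, that is, an $(E\rtimes C)$-torsor over $A((t))$. The action of $E\rtimes C$ on the space $W$ then gives a lisse sheaf $W(f)$.

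The surjection $G_{K_m}\to M$ defined by $W$ is given by $\phi x-x=f_0$, for a unique $f_0\in\bigoplus_{i>0,\,p\nmid i}M\otimes ku^{-i}$. By uniqueness, $f_0$ is $C$-invariant. Its pole order is at most $m/p$, by the hypothesis on the slope. As $H^1(C,M)=0$, the representations $W$ and $W(f_0)$ define conjugate maps to $M\rtimes C$. Hence $W\cong\theta\otimes W(f_0)$ for a character $\theta$.

Step 3. We choose the deformation. Consider the integers $j$ for which $vu^{-j}$ is $C$-invariant for some non-zero $v\in M\otimes k$. They form a non-empty union of classes modulo $m$. This union is stable under $j\mapsto-j$, because $M$ is symplectic. It contains no $j$ with $m\mid2j$, by Step 1. So it contains some $j_0$ with $0<j_0<m/2$.

Choose $j$ prime to $p$ in $\{m-j_0,m+j_0\}$ if $p$ is odd, and in $\{m-j_0,2m-j_0\}$ if $p=2$. Put $J=j/m$. Then
\[
J>\frac12\geq\frac1p,\qquad\rho:=\max\Bigl(J+\frac Jp,\ J+\frac1p\Bigr)<r_p.
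\]
Let $v$ be a corresponding eigenvector. Its eigenvalue is not $\pm1$, so $B(v,v)=0$. Put $f=f_0+cvu^{-j}$, and let $W'$ be the generic fiber of $\theta\otimes W(f)$.

For each non-zero linear form $\lambda:M\to\bF_p$, the element $\lambda(f)$ is non-zero and involves only negative powers of $u$ with exponent prime to $p$. So wild inertia still maps onto $M$, and hence onto $E$. Thus $W'$ is $P$-irreducible. Some $\lambda(f)$ has pole order $j$, so the ramification group of index $J$ does not act on $W'$ by scalars. All twists of $W'$ therefore have slope at least $J$.

Step 4. It remains to prove that $W(f_0)$ and the generic fiber of $W(f)$ have slope at most $\rho$. Then $\theta$ and $W'$ do too. We treat both cases at once by regarding $c$ as a constant, possibly $0$.

We use the following criterion. Let $k((\tau))/k((u))$ be Galois with group $\Gamma$, and write $u=h(\tau)$. The series $h$ defines a cover of the open unit disc over a completed algebraic closure of $k((u))$. If this cover splits over the disc $|U/u-1|\leq|u|^q$, then $\Gamma^q=1$. Indeed, $h(T)-u$ is a unit times $\prod_\gamma(T-\gamma\tau)$. So the preimage of the disc is the union of the discs $|T-\gamma\tau|\leq|\tau|^{1+q'}$, where $q'$ is the lower index corresponding to $q$. These are disjoint exactly when $\Gamma_{q'}=1$.

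Let $r>\rho$. We must split \eqref{lang} over the disc $|U/u-1|\leq|t|^r$. We use sup norms, and maximum norms in an $\bF_p$-basis of $M$. Fix a solution $(x,z)$ at $U=u$, and write $f(U)=f+\Delta$. Then
\[
|f|\leq|t|^{-J},\qquad|x|\leq|t|^{-J/p},\qquad|\Delta|\leq|t|^{r-J}<1.
\]
The series $\xi=-\sum_{i\geq0}\phi^i\Delta$ satisfies $\phi\xi-\xi=\Delta$. So $(x+\xi,z+\zeta)$ is a solution on the disc provided that
\[
\zeta^p-\zeta=B(\Delta,x)+B(\Delta,\xi)+B(f,\xi+\Delta)-B(f,\Delta).
\]
The first three terms have norms at most $|t|^{r-J-J/p}$, $|\Delta|^2$ and $|t|^{p(r-J)-J}$. Since $B(v,v)=0$ and $|f_0|\leq|t|^{-1/p}$, the last has norm at most $|t|^{r-J-1/p}$. All four norms are $<1$, so $\zeta$ exists.
\end{proof}

\begin{proposition}\label{chains}
The following assertions hold for every power $n$ of $p$.
\begin{itemize}
\item[$(\mathrm A_n)$] Let $V$ be $P$-irreducible of type $(n,s)$, with $n\nmid s$. Put $g=\gcd(n,s)$, and suppose that $g=1$ or $s/g\geq2$. Then a chain of pure representations of slope $s/n$ leads from $V$ to a generic representation.
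\item[$(\mathrm B_n)$] Let $r\geq r_p$ be a real number, and let $W$ be $P$-irreducible of rank $n$ and slope $<r$. Then a chain with slopes $<r$ leads from $W$ to a monomial representation.
\item[$(\mathrm C_n)$] Let $R$ be $P$-irreducible of rank $n$ and integral slope $r\geq1$. Suppose that $n=1$ or $r\geq r_p$. Then a chain of pure representations of slope $r$ leads from $R$ to a generic representation.
\end{itemize}
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=1$ only $(\mathrm C_1)$ needs proof. It follows by replacing each of $a_1,\dots,a_r$ in \eqref{normalform} in turn by $a_m+c$, with a new variable $c$ each time. Let $n>1$.

$(\mathrm A_n)$. Write $V$ as in \eqref{henniart}. The integer $s/g$ is prime to $p$, so $s/g\geq2$ implies $s/g\geq r_p$. Hence $(\mathrm C_g)$ applies to $R$. Induce the resulting chain from $K_e$ to $K$, and apply Lemma \ref{fourierfamily}.

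$(\mathrm B_n)$. Suppose first that $W=\Ind_{L/K}W_1$ with $L\neq K$. Then $W_1$ is $P$-irreducible of smaller rank. The group $G_K^r$ acts trivially on $W$, so it is contained in $G_L$. It equals $G_L^{r'}$, where $r'\geq r$ is given by the Herbrand function. Apply (B) to $W_1$ and $r'$, and induce the resulting chain.

Suppose next that $W$ is primitive. We may twist by characters of slope $<r$. By Lemma \ref{twist}, we may therefore assume that the slope of $W$ is not an integer. If it is at most $1/p$, apply Lemma \ref{heisenberg} and then Lemma \ref{twist} again. We are reduced to a $P$-irreducible representation whose slope lies strictly between $1/p$ and $r$ and is not an integer. The numerator of this slope is at least $2$. Now $(\mathrm A_n)$ and Proposition \ref{genericmonomial} give the required chain.

$(\mathrm C_n)$. Write $R=\chi_r(a)\otimes W$ with $W$ of slope $<r$. By $(\mathrm B_n)$, a chain with slopes $<r$ leads from $W$ to some $\Ind_{L/K}\theta$. Here we keep the notation $K$ after enlarging the constant field. As above, $G_K^r=G_L^{r'}$, and $r'$ is the slope of $\chi_r(a)|_{G_L}$. Applying \eqref{swind} to this character gives $r'=nr-w_{L/K}$.

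We have $\Sw\theta\leq r'-1$. If the inequality is strict, replace $\theta$ by its generization $\theta\chi_{r'-1}(c)$. Then $\Ind_{L/K}\theta$ has slopes $<r$ and Swan conductor $nr-1$. It is irreducible, because a composition factor of rank $n_i$ has Swan conductor at most $n_ir-1$. By $(\mathrm A_n)$, we may continue the chain to a generic representation of type $(n,nr-1)$. Twist the whole chain by $\chi_r(a)$, and finally replace $a$ by $a+c$. All members of the new chain are pure of slope $r$, and the last one is generic.
\end{proof}

\begin{theorem}\label{density}
Let $V$ be $P$-irreducible, of non-integral slope $\rho>1/p$. Then a chain of pure representations of slope $\rho$ leads from $V$ to a monomial representation.
\end{theorem}

\begin{proof}
The numerator of $\rho$ is at least $2$. Apply $(\mathrm A_n)$ and Proposition \ref{genericmonomial}.
\end{proof}

\section{Existence of sharp lifts}

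\subsection{}
We denote by $\cO$ a discrete valuation ring finite over $\mathrm W(k)$, which we enlarge when necessary. A \emph{lift} of a representation $V$ consists of a finite subset $\Sigma$ of the maximal ideal of $\cO$ containing $0$, a lisse sheaf $\cV$ on
\[
\Spec\cO[[t]]\bigl[(t-a)^{-1}:a\in\Sigma\bigr],
\]
and an isomorphism $\cV|_{k((t))}\cong V$. For $a\in\Sigma$, the \emph{drop} $d_a(\cV)$ is the codimension of the invariants of the inertia group at the point $t=a$ of the generic fiber. We put
\[
d(\cV)=\sum_{a\in\Sigma,\ a\neq0}d_a(\cV).
\]
The lift is \emph{sharp} if $d(\cV)\leq\Sw V$. A translation $t\mapsto t-a$ does not change the special fiber, so any point of $\Sigma$ can be moved to the origin.

\begin{lemma}\label{nearby}
Let $Y$ be a smooth projective curve over $\cO$, and $\cL$ a lisse sheaf on the complement of a finite union of sections. Suppose that at a closed point $z$, with $\widehat\cO_{Y,z}=\cO[[t]]$, the sheaf $\cL$ is given by a lift $\cV$ of $V$. Near $z$, let $\cF$ be the extension of $\cL$ by direct image at the points $a\neq0$ of the generic fiber, and by zero along $t=0$.

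Then the nearby cycles of $\cF$ at $z$ lie in degree $1$ and have dimension $d(\cV)-\Sw V$. In particular, every lift satisfies $d(\cV)\geq\Sw V$. If $\cV$ is sharp, then $\cF$ is ULA over $\cO$ near $z$.
\end{lemma}

\begin{proof}
The sheaf $\cF$ contains the extension by zero of $\cL$. The quotient has a stalk of dimension $\rk V-d_a$ at each $a\neq0$, and no other stalks near $z$. By \ref{DL}(b), the nearby cycles of $\cF$ lie in degrees $0$ and $1$, and have Euler characteristic $\Sw V-d(\cV)$. A section of $\cF$ on the geometric Milnor fiber vanishes near $t=0$. It therefore vanishes everywhere, since this fiber is irreducible and $\cF$ has no sections with finite support on it. This proves the first assertion.

The inequality follows by taking a globalization. For a sharp lift, the nearby cycles and the stalk $\cF_z$ are both zero. So $\cF$ is locally acyclic, and hence ULA \cite[Corollary 6.6]{LZ}.
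\end{proof}

\begin{lemma}\label{operations}
The existence of a sharp lift is preserved by direct sums, by tensor products with tame representations, and by induction.
\end{lemma}

\begin{proof}
The first two assertions are clear, using tame lifts. Let $L=k((\tau))$ have degree $N$ over $K$, and write $t=\tau^Nh(\tau)$ with $h$ a unit. Lifting $h$ gives a finite flat map $\pi:\Spec\cO[[\tau]]\to\Spec\cO[[t]]$. By Weierstrass preparation, $dt/d\tau$ has exactly $w_{L/K}$ zeros other than $\tau=0$, counted with multiplicity. Let $\cW$ be a lift of $W$. If $e_b$ denotes the ramification index of $\pi$ at $b$, then
\[
d_a(\pi_*\cW)=\sum_{\pi(b)=a}\bigl(d_b(\cW)+(e_b-1)\rk W\bigr).
\]
Hence $d(\pi_*\cW)=d(\cW)+w_{L/K}\rk W$. Compare with \eqref{swind}.
\end{proof}

\begin{lemma}[{\cite{OW, Pop}}]\label{oort}
A character $\chi$ of $p$-power order and Swan conductor $r\geq1$ has a lift ramified at exactly $r+1$ points. At one of them the inertia character has order $p$. Consequently, every monomial representation has a sharp lift.
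\end{lemma}

\begin{proof}
By the theorem of Obus--Wewers and Pop, the cyclic extension $k[[z]]/k[[t]]$ defined by $\chi$ lifts to a cyclic extension $\cO[[z]]/\cO[[t]]$. The intermediate rings are power series rings lifting the intermediate extensions. For each of them, the different has the same degree on the two fibers (cf. \cite{GM}). By the conductor--discriminant formula and induction on the order, the lift of each non-trivial $\chi^{p^i}$ has $\Sw(\chi^{p^i})+1$ branch points. As $\Sw(\chi^p)<r$, some branch point of the lift of $\chi$ is not one of its $p$-th power. The last assertion follows from Lemma \ref{operations}.
\end{proof}

\begin{proposition}\label{fourierlift}
If $W$ has a sharp lift, then $\chi\otimes\fF W$ has a sharp lift for every character $\chi$.
\end{proposition}

\begin{proof}
Put $V=\fF W$ and $n=\rk V=\rk W+\Sw W$. We may assume that $\chi$ has $p$-power order. Let $\zeta\in\cO$ be a primitive $p$-th root of unity, and put $\lambda=\zeta-1$. As in \cite{SOS}, the equation
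\[
\bigl((1+\lambda z)^p-1\bigr)/\lambda^p=v
\]
defines an \'etale $\bZ/p$-torsor over $\Spec\cO[v,(1+\lambda^pv)^{-1}]$. Through $\psi$, it gives a rank $1$ sheaf $\cK(v)$. Its special fiber is $\cL_\psi(v)$. Its generic fiber is a Kummer sheaf $\cL_\varepsilon(1+\lambda^pv)$, with $\varepsilon$ of order $p$.

Step 1. We lift the Fourier transform. Fix $b\in\cO$ with residue $\bar b$, and a positive integer $i$ prime to $p$. Put $\mu=\lambda^p/i$. Globalize a sharp lift of $W$, extend it as in Lemma \ref{nearby}, and translate it by $b$. We obtain a ULA sheaf $\cF$ on the $y$-line over $\cO$. It is tame at $\infty$ and lisse outside a finite set $\Sigma\subset\cO$ containing $b$. Put $\delta_a=\rk W-\dim\cF_a$ for $a\in\Sigma$, the stalk being taken on the geometric generic fiber. Then
\[
\delta_b=\rk W,\qquad\sum_{a\neq b}\delta_a=\Sw W.
\]

Let $T=\Spec\cO[t,t^{-1},(t+\mu a)^{-1}:a\in\Sigma]$, and let $\pi:\bP^1_T\to T$ be the projection. Extend $\cF(y)\otimes\cK(y/(it))^{\otimes i}$ by zero to $\bP^1_T$. With $y'=1/y$, the divisor $D=\{y'(ty'+\mu)=0\}$ is finite and flat over $T$, and is disjoint from the sections in $\Sigma$. Away from $D$ our sheaf is ULA over $T$, because $\cF$ is ULA and the kernel is lisse.

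Along $D$, the function $\varphi$ of \ref{DL} is constant, equal to $2\rk W$. Indeed, in characteristic $0$ there are two tame points, and in characteristic $p$ there is one point, where all slopes equal $1$. So the sheaf is ULA everywhere, and its first higher direct image $\cH$ under $\pi$ is lisse on $T$. By \ref{laumon}(b), $\cH$ gives a lift of $\chi_1(\bar b)\otimes V$ at $t=0$.

Step 2. We bound the drops of $\cH$. On the geometric generic fiber,
\begin{equation}\label{conv}
\cH=\cL_{\varepsilon^i}(t)^{-1}\otimes\cC,\qquad\cC_t=H^1_c\bigl(\bA^1,\cF(y)\otimes\cL_{\varepsilon^i}(t+\mu y)\bigr),
\end{equation}
where the Kummer sheaf in the second formula is extended by zero. The sheaf $\cC$ is defined on the whole $t$-line and is lisse of rank $n$ outside $-\mu\Sigma$.

In the coordinates $(y,t+\mu y)$, the sheaf $\cF(y)\otimes\cL_{\varepsilon^i}(t+\mu y)$ is an external product of two sheaves without punctual sections. So its shift by $2$ is perverse. Direct image with compact support along an affine map is left exact for the perverse $t$-structure. Hence $\cC$ has no punctual sections, and its stalks inject into the inertia invariants. The Euler characteristic formula gives $\dim\cC_{-\mu a}\geq\sum_{a'\neq a}\delta_{a'}=n-\delta_a$. Therefore
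\begin{equation}\label{drop}
d_{-\mu a}(\cC)\leq\delta_a\qquad(a\in\Sigma).
\end{equation}

Step 3. Put $r=\Sw\chi$. If $r=0$, take $b=0$. By \eqref{drop}, $d(\cH)\leq\Sw W=\Sw V$, so $\cH$ is sharp.

If $r\geq1$, then $\Sw(\chi\otimes V)=nr$, because $V$ has slopes $<1$. For a unit $b$, \eqref{drop} gives $d(\cH)\leq n$. This settles the case $r=1$, where $\chi=\chi_1(\bar b)$.

If $r\geq2$, take $b=1$ and write $\chi=\chi'\chi_1(1)$, so that $\Sw\chi'=r$. By Lemma \ref{oort}, $\chi'$ has a lift $\cL$ with an inertia character of order $p$ at $0$ and with $r$ other branch points. Choose $i$ so that this inertia character is that of $\cL_{\varepsilon^i}(t)$. Since $\cC$ is lisse at $0$, \eqref{conv} shows that $\cL\otimes\cH$ is unramified at $0$. Its drop is at most $n$ at each of the $r$ other branch points of $\cL$. Its remaining drops add up to at most $n$. Move one of those $r$ points to the origin. We obtain a lift of $\chi\otimes V$ with $d\leq(r-1)n+n=nr$.
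\end{proof}

\begin{lemma}\label{descent}
Let $A$ be a valuation ring with residue field $k$ and algebraically closed fraction field $\Omega$ of characteristic $0$. Let $\Sigma$ be a finite subset of its maximal ideal containing $0$, and $\cL$ a lisse sheaf on $\bA^1_\Omega-\Sigma$. Suppose that $\cL$ is unramified at the Gauss valuation of $\Omega(t)$. Let $V$ be the local monodromy at $0$ of the resulting representation of the Galois group of $k(t)$. Then $V$ has a lift, with set $\Sigma'$, and there is a bijection $\Sigma\to\Sigma'$ preserving $0$ and all drops.
\end{lemma}

\begin{proof}
The sheaf $\cL$ is given by a torsor under a finite group $\Gamma$. By hypothesis, the generic fiber of this torsor extends to a torsor over $A[t,1/f]$, for some $f\in A[t]$ with non-zero reduction. Choose a finitely generated subring $A_0\subset A$ containing $\Sigma$ over which the latter torsor is defined. After enlarging $A_0$, we find a non-zero $\beta\in A_0$ such that the torsor on $\bA^1-\Sigma$ and the identification of the two torsors are defined over $A_0[1/\beta]$. We may assume that $|\Gamma|$ and the non-zero differences of elements of $\Sigma$ are invertible in this ring. By Abhyankar's lemma, the conjugacy classes of the inertia groups along $\Sigma$ are constant over $\Spec A_0[1/\beta]$.

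The map $A_0\to k$ defines a closed point of $\Spec(A_0\otimes_\bZ\mathrm W(k))$. The element $p\beta$ is not a zero divisor on this scheme. So the local ring at that point has a one-dimensional quotient domain in which $p\beta\neq0$. This domain is finite over $\mathrm W(k)$. Its normalization gives a map $A_0\to\cO$ which lifts $A_0\to k$ and does not kill $\beta$.

Pull back the two torsors to $\cO$ and glue them. The result is defined on an open subset of $\bA^1_\cO-\Sigma'$ containing all points of codimension $1$, where $\Sigma'$ is the image of $\Sigma$. By Zariski--Nagata purity it extends to $\bA^1_\cO-\Sigma'$. It gives the required lift.
\end{proof}

\begin{proposition}[cf. \cite{Pop}]\label{pop}
Let $V'$ be a generization of $V$ with $\Sw V'=\Sw V$. If $V'$ has a sharp lift, then so does $V$.
\end{proposition}

\begin{proof}
Globalize the family to a lisse sheaf $\cM$ on $\bG_{m,k[[c]]}$. Its fiber $\cM_{k'}$ is tame at $\infty$ and has local monodromy $V'$ at $0$. Let $(\Sigma,\cV')$ be a sharp lift of $V'$ over a finite extension $\cO'$ of $\mathrm W(k')$. By Lemma \ref{patching}, $\cM_{k'}$ and $\cV'$ come from a lisse sheaf $\cL$ on $\bA^1_{\cO'}-\Sigma$.

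Let $\Omega$ be an algebraic closure of the fraction field of $\cO'$. Compose its valuation, whose residue field is $k'$, with the $c$-adic valuation of $k'$. This gives a valuation ring $A\subset\Omega$ with residue field $k$. Its Gauss valuation is the composite of the two Gauss valuations. The sheaf $\cL_\Omega$ is unramified at the first, with residual sheaf $\cM_{k'}$. The sheaf $\cM_{k'}$ is unramified at the second, with residual sheaf $\cM_k$. So Lemma \ref{descent} applies. It gives a lift $\cV$ of $V$ with $d(\cV)=d(\cV')\leq\Sw V$.
\end{proof}

\begin{theorem}\label{sharp}
Every representation has a sharp lift.
\end{theorem}

\begin{proof}
We use induction on the rank $n$ of $V$. By \eqref{clifford} and Lemma \ref{operations}, we may assume that $V$ is $P$-irreducible. By Lemma \ref{oort}, we may assume that $n>1$. Write $V=\theta\otimes V'$ as in Lemma \ref{twist}, where the slope $\rho$ of $V'$ is not an integer.

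If $\rho<1$, then $V'=\fF W$ with $\rk W=n-\Sw V'<n$. We conclude by induction and Proposition \ref{fourierlift}.

If $\rho>1$, take the chain given by Theorem \ref{density} for $V'$ and twist it by $\theta$. Since $\rho\neq\Sw\theta$, all members of the twisted chain are pure of slope $\max(\rho,\Sw\theta)$. The last member is monomial, so it has a sharp lift by Lemma \ref{oort}. Applying Proposition \ref{pop} along the chain gives a sharp lift of $V$.
\end{proof}

\begin{corollary}\label{reflections}
Every representation $V$ has a lift such that $\Sigma-\{0\}$ consists of exactly $\Sw V$ points, each of drop $1$.
\end{corollary}

\begin{proof}
An automorphism $g$ with $\rk(g-1)=d$ is a product of $d$ pseudo-reflections. Indeed, if $gv\neq v$, choose a hyperplane containing $\ker(g-1)$ and neither $v$ nor $gv$. Let $g_1$ fix this hyperplane pointwise and send $v$ to $gv$. Then $g_1^{-1}g-1$ has rank $d-1$.

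Globalize a sharp lift of $V$, and let $\cL$ be its geometric generic fiber, over a field $\Omega$. Discard the non-zero points of drop $0$. Let $a\neq0$ have drop $d\geq1$ and monodromy $g$. By the Riemann existence theorem, there is a lisse sheaf on $\bA^1_\Omega-\{b_1,\dots,b_d\}$ whose local monodromies are pseudo-reflections with product $g$. Pull it back by $(t-a)/c^m$, where $m$ is the order of $g$. The pull-back is unramified along $c=0$. By purity, it is lisse on $\Spec\Omega[[c,t-a]]$ outside the sections $t=a+c^mb_i$. Its fiber at $c=0$ is the local monodromy of $\cL$ at $a$.

Patch these sheaves with $\cL$ over $\Omega[[c]]$, using constant families at $0$ and $\infty$. Compose the $c$-adic valuation of $\overline{\Omega((c))}$ with the valuation of $\Omega$, and apply Lemma \ref{descent} as in Proposition \ref{pop}. The number of points is $\Sw V$ by Lemma \ref{nearby}.
\end{proof}

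\section{Lifting of constructible sheaves}

We take the notation of \ref{introsetting}. Each constructible sheaf below is built over some finite extension $\cO$ of $\mathrm W(k)$ and then pulled back to $S$.

\subsection{}\label{construction}
For each $\sigma$ in \eqref{clifford}, fix a sharp lift $\wt\sigma$. For the trivial orbit we take $\sigma=1$ and the constant lift. Let $\pi_e$ be the cover defined by $t^{1/e}$, and let $\wt T_\sigma$ be the tame lift of $T_\sigma$. Put
\begin{equation}\label{localfunctor}
\Phi(V)=\bigoplus_\sigma\pi_{e*}(\wt\sigma\otimes\wt T_\sigma).
\end{equation}
By the proof of Lemma \ref{operations}, this is a sharp lift of $V$, functorial in $V$. Both $\Phi(V)$ and its inertia invariants at any point $a\neq0$ are exact in $V$, since $T_\sigma$ is. Moreover, $\Phi(V)$ contains the constant sheaf $V^{G_K}$.

For each closed point $z$ of $X_s$, fix a section $e_z$ through $z$ and a local equation $t_z$ for it. Let $\cG$ be a constructible sheaf on $X_s$, lisse on $U=X_s-Z$ with $Z$ finite. Let $V_z$ be its local monodromy at $z\in Z$. By Lemma \ref{patching}, $\cG|_U$ and the $\Phi(V_z)$ define a lisse sheaf $\cL$ on $X-D$. Here $D$ is a finite union of sections which contains the $e_z$ for $z\in Z$ and is disjoint from $U$.

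Let $j:X-D\to X$ be the inclusion. We define $\wt\cG$ to be $j_*\cL$ outside the sections $e_z$, $z\in Z$, and the constant sheaf $\cG_z$ on $e_z$. The gluing map is
\[
\cG_z\longrightarrow V_z^{G_K}\longrightarrow e_z^*j_*\cL,
\]
where the first arrow is the specialization map of $\cG$. If $\cG$ is lisse at $z$, then $\wt\cG$ is lisse near $z$. Hence $\wt\cG$ does not depend on $Z$.

\subsection{Proof of Theorem \ref{main}}\label{proofmain}
The construction is functorial and is exact on every stalk. Properties (i) and (ii) hold by construction.

Near $z\in Z$, the sheaf $\wt\cG$ is an extension of a constant sheaf on $e_z$ by the sheaf $\cF$ of Lemma \ref{nearby}. Both are ULA, which proves (iii). The assertion on cohomology in (v) follows by proper base change.

Let $n$ be the generic rank of $\cG$. Consider the cycle
\[
-n[\bT^*_X(X/S)]-\sum_a\bigl(n-\dim\wt\cG_{a(\eta)}\bigr)[\bT^*(X/S)\times_Xa(S)],
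\]
where $a$ runs over the sections in $D$. Its components are flat over $S$. Its generic fiber is $CC(\wt\cG|_{X_\eta})$, by \eqref{cc}. By Lemma \ref{nearby}, the coefficients of the sections through $z$ add up to
\[
n-\dim\cG_z+d(\Phi(V_z))=n-\dim\cG_z+\Sw V_z.
\]
So its special fiber is $CC(\cG)$. This proves (iv).

Finally, let $\alpha:\wt\cG|_{X_\eta}\to\wt\cG'|_{X_\eta}$ be a morphism, and choose $Z$ and $D$ suitable for both sheaves. The scheme $X-D$ is normal and integral, so $\pi_1(X_\eta-D)\to\pi_1(X-D)$ is surjective. Hence $\alpha$ extends uniquely to a map $\cL\to\cL'$. This map restricts to some $\beta_U:\cG|_U\to\cG'|_U$. It is the map obtained from $\beta_U$ by patching, because a morphism of lisse sheaves on $X-D$ is determined by one stalk. At the points $e_z(\eta)$, the morphism $\alpha$ gives maps $\cG_z\to\cG'_z$. They commute with the specialization maps, since $V_z'^{\,G_K}\to e_z^*j_*\cL'$ is injective. So $\alpha$ comes from a unique morphism $\cG\to\cG'$. This proves (v). \qed

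\begin{corollary}\label{ladic}
Let $\cG$ be a lisse $\overline{\mathbb Q}_\ell$-sheaf on a dense open subset $U$ of $X_s$. Its extension by zero is the special fiber of a ULA $\overline{\mathbb Q}_\ell$-sheaf on $X$ which is lisse outside a finite union of sections disjoint from $U$.
\end{corollary}

\begin{proof}
Choose a lattice in $\cG$ over the ring of integers $R$ of a sufficiently large finite extension of $\mathbb Q_\ell$. Let $\sigma$ be one of the finitely many representations occurring in \eqref{clifford} for the local monodromies of its reduction. Globalize $\wt\sigma$ to $\bA^1_\cO-\Sigma$. The fundamental group of the geometric generic fiber is free on generators of inertia groups at the points of $\Sigma$. Lift their images to matrices $g_a$ over $R$ such that each $g_a-1$ has free cokernel. This defines a lisse $R$-sheaf on the geometric generic fiber, whose local invariants commute with reduction.

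The inertia group of the Gauss valuation is pro-$p$, because the value group is divisible. It acts trivially modulo the maximal ideal of $R$, and so it acts trivially. By purity, the reduction modulo each $\ell^m$ extends to a lisse sheaf on $\bA^1-\Sigma$ over some finite extension of $\cO$. The special fibers define a lift $\hat\sigma$ of $\sigma$ to $R$.

Since $P$ is pro-$p$, the decomposition \eqref{clifford} holds over $R$ with $\hat\sigma$ in place of $\sigma$. Apply \ref{construction} modulo $\ell^m$ for all $m$. We obtain a compatible system of flat sheaves on $X$, lisse outside a fixed union of sections. Each of them is a successive extension of the sheaf obtained modulo the maximal ideal of $R$, and is therefore ULA.
\end{proof}

\section{Failure in equal characteristic and for a fixed monodromy group}

\begin{example}\label{exequal}
Let $\chi$ be a wild character. Let $\cL$ be a lisse sheaf on the complement of a finite union of sections in $\Spec k[[c,t]]$, with special fiber $\chi$. Suppose that $\cL$ is tame along these sections, possibly after a finite extension of $k[[c]]$. Then its $p$-primary part is unramified along them. By purity that part is trivial, which is absurd. So Theorem \ref{introlocal} has no analogue with tame generic fiber in equal characteristic.
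\end{example}

\begin{example}\label{exgroup}
Let $p$ and $\ell$ be odd, and let $V=\Ind_{K_2/K}(\omega\chi_1(1))$, where $\omega$ is the quadratic character of $G_{K_2}$. Then $\Sw V=1$, and the image $\Gamma$ of $G_K$ is a subgroup of $\mathrm{SL}_2(\Lambda)$ of order $4p$. Every $g\neq1$ in $\Gamma$ is semisimple with $\rk(g-1)=2$. Hence a lift $\cV$ of $V$ with monodromy group $\Gamma$ has even $d(\cV)$. By Lemma \ref{nearby} it is not sharp, and it has non-zero vanishing cycles. The monodromy group of every sharp lift of $V$ is therefore strictly larger than $\Gamma$.
\end{example}

\end{document}
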